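\documentclass[runningheads,envcountsame,a4paper]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ftwo}{\mathbb F_2}
\newcommand{\Gr}{\mathfrak G}
\newcommand{\TB}{\mathcal T_B}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\w}{\mathbf w}
\newcommand{\y}{\mathbf y}
\newcommand{\add}[2]{\langle #1\mathrel{+{=}}#2\rangle}

\begin{document}
\mainmatter

\title{On Infinite Torsion Groups Generated by~Reversible Cellular Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{On Infinite Torsion Groups of Reversible Cellular Automata}
\institute{}
\maketitle

\begin{abstract}
The subject of this paper is the Burnside problem for groups of one-dimensional
reversible cellular automata, that is, for subgroups of the automorphism groups
of full shifts. Mealy automata, whose memory may last indefinitely, have long
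been known to generate infinite torsion groups. A cellular automaton only sees
a window of bounded width. We prove that the first Grigorchuk group nevertheless
embeds in the automorphism group of the one-sided full shift on three letters,
and in that of every non-trivial two-sided full shift. Finitely many reversible
cellular automata can therefore generate an infinite torsion group of
intermediate growth.

\keywords{reversible cellular automaton, Mealy automaton, Burnside problem,
Grigorchuk group, self-liftable path}
\end{abstract}

%-----------------------------------------------------------------------
\section{Introduction}

This paper settles the Burnside problem for groups of reversible cellular automata.

\medbreak
A group is \emph{torsion} when each of its elements has finite order. For a given
class of groups, the \emph{Burnside problem} asks whether the finitely generated
torsion members are finite, and the \emph{Milnor problem} asks whether every
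finitely generated member has either polynomial or exponential growth. Both
answers are positive for linear groups. Both are negative for groups generated by
Mealy automata: the first Grigorchuk group~$\Gr$ is an infinite
$2$-group~\cite{Gri80} of intermediate growth~\cite{Gri84}.

\medbreak
The reversible cellular automata over a finite alphabet~$\Sigma$ form the
automorphism group~$\Aut(\Sigma^\Z)$ of the full shift. Its subgroups have been
studied since Hedlund~\cite{Hed69} found all finite groups among them. This group
is residually finite and contains free groups~\cite{BLR88}. It also contains all
right-angled Artin groups, and all countable groups which are both locally finite
and residually finite~\cite{KR90}. More recently, it was shown to violate the Tits
alternative~\cite{Sal19} and to have distortion elements~\cite{CS24}. The
automorphism group of the one-sided full shift is far more constrained: it has
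order~$2$ for a binary alphabet~\cite{Hed69}, and in general the size of the
alphabet restricts the composition factors of its finite subgroups~\cite{BFK90}.

To our knowledge, the Burnside and Milnor problems have remained open for the
subgroups of both groups; see~\cite{CS24,KR90,Sal18,Sal22} for the surrounding
embedding questions. The group~$\Gr$ is known to act by local rules on a suitable
minimal subshift, inside its topological full group~\cite{MB15}. On a full shift,
however, the infinitely many relations of~$\Gr$ have to hold on every
configuration, however ill-formed.

\medbreak
We prove that~$\Gr$ embeds in the automorphism group of the one-sided full shift
over any alphabet with at least three letters. This bound is optimal. The
two-sided case follows, for any alphabet with at least two letters.

Godin, Klimann, and Picantin~\cite{GKP15}
follow the connected components of the powers of a reversible Mealy automaton
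along a \emph{self-liftable path}. A single collision between two transitions is
reproduced at every level of such a path, so the components grow exponentially.
They use this growth to rule out torsion. We use a similar growth as a clock: a word of
length~$n$ runs through a component of size~$2^n$, whereas a local rule reading
such words can be computed in polynomially many steps. There is thus enough time
for the cellular automata to compute their own action on a shorter, encoded
configuration. We obtain an action which in turn lifts to itself, and this second
self-lifting carries the relations of~$\Gr$ through all levels.

Three ingredients are borrowed. Self-simulation goes back to
G\'acs~\cite{Gac01} and is the basis of the fixed-point tilings of Durand,
Romashchenko, and Shen~\cite{DRS12}. Cutting arbitrary configurations into
invariant zones is the principle of the marker and conveyor belt
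constructions~\cite{BLR88,KR90,Sal18}. Computing by commutators with uninitialized
memory comes from circuit theory~\cite{Bar95,Bar89,BC92} and has been applied to
cellular automata in~\cite{CS24,Sal22}. We prove everything we need about these
techniques.

\medbreak
Section~\ref{sec-mealy} fixes the notation for Mealy automata and shifts.
Section~\ref{sec-cc} describes the components which serve as a clock.
Section~\ref{sec-gates} introduces a group of elementary cellular automata and
shows how to compute in it. In Section~\ref{sec-lift} we define self-liftable
programs and show that any of them yields a copy of~$\Gr$.
Section~\ref{sec-main} constructs such a program and concludes.

%-----------------------------------------------------------------------
\section{Mealy Automata and Shifts}\label{sec-mealy}

Groups act on the left, so products of transformations are applied from right to
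left. We identify~$X=\{0,1\}$ with the field~$\Ftwo$, and write~$[P]\in\Ftwo$ for
the truth value of a statement~$P$.

\medbreak
A \emph{Mealy automaton} over~$X$ has a finite set of states and, for each
state~$g$ and each letter~$\xi$, one transition
$g\xrightarrow{\xi\,\mid\,g(\xi)}g|_\xi$. States act on words by
$g(\xi\w)=g(\xi)\,g|_\xi(\w)$. The automaton is \emph{invertible} if each state
permutes the letters, and \emph{reversible} if each letter permutes the states.
Exchanging the roles of states and letters gives the \emph{dual} automaton, so the
dual of an invertible automaton is reversible.

The \emph{Grigorchuk automaton} has an identity state~$\id$ and four other states
$a,b,c,d$. The state~$a$ exchanges the two letters, the others fix them, and
\[
\begin{array}{c|cccc}
g&a&b&c&d\\\hline
g|_0&\id&a&a&\id\\
g|_1&\id&c&d&b
\end{array}
\]
Let~$V=\{\id,b,c,d\}$ be the Klein four-group and let~$F$ be the free product
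$\langle a\mid a^2\rangle*V$. The two lower rows of the table define homomorphisms
on~$V$. Hence~$F$ acts on~$X^*$, and each~$g\in F$ has well-defined
\emph{sections}~$g|_\w\in F$, with
\[
(gg')|_\w=g|_{g'(\w)}\;g'|_\w
\qquad\text{and}\qquad
g|_{\w\w'}=(g|_\w)|_{\w'}\,.
\]

\begin{definition}
Let~$K$ be the kernel of the action of~$F$ on~$X^*$. The \emph{first Grigorchuk
group} is~$\Gr=F/K$.
\end{definition}

Let~$\varepsilon_j(g)\in\Ftwo$ be the parity of the permutation induced by~$g$
on~$X^j$. Each~$\varepsilon_j$ is a homomorphism which vanishes on~$K$. The values
of~$(\varepsilon_1,\varepsilon_2,\varepsilon_3)$ on~$a,b,c,d$ are respectively
\[
(1,0,0),\qquad(0,1,1),\qquad(0,1,0),\qquad(0,0,1).
\]
Thus~$\varepsilon=(\varepsilon_2,\varepsilon_3)$ vanishes on~$a$ and restricts to
an isomorphism~$V\to\Ftwo^2$.

Write~$|g|$ for the word length in~$F$ with respect to~$\{a,b,c,d\}$. The
following fact is classical~\cite{Gri80}.

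\begin{lemma}\label{lem-contract}
Let~$g\in K\setminus\{\id\}$ and let~$\w$ be a non-empty word. Then~$g|_\w$ belongs
to~$K$ and is shorter than~$g$.
\end{lemma}

\begin{proof}
The subgroup~$K$ is clearly closed under sections. It contains no generator, so
$|g|\geq2$. A reduced word for~$g$ has at most~$(|g|+1)/2<|g|$ letters from~$V$.
Each of them contributes at most one letter to~$g|_\w$, and the letters~$a$
contribute none.
\qed\end{proof}

Let~$\Sigma$ be a finite alphabet. To match the direction in which Mealy automata
read, we realize the \emph{one-sided full shift} as the space~$\Sigma^{-\N}$ of
left-infinite sequences, with the map which erases the last letter. The
group~$\Aut(\Sigma^{-\N})$ consists of the homeomorphisms which commute with this
map. Equivalently, it consists of the bijections given by a \emph{local rule}: the
new letter at each position is a fixed function of the old letter and of a bounded
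number of preceding ones. Applying the same rules to bi-infinite sequences
embeds~$\Aut(\Sigma^{-\N})$ in~$\Aut(\Sigma^\Z)$.

%-----------------------------------------------------------------------
\section{On the Shape of the Connected Components}\label{sec-cc}

The dual of the Grigorchuk automaton is reversible, and the connected components
of its $n$-th power are the orbits of~$F$ on~$X^n$. In the terminology
of~\cite{GKP15}, the components of~$1,11,111,\dots$ form a \emph{1-self-liftable
path}: erasing the first letter maps each of them into the previous one. Moreover
the dual automaton has a collision,
\[
0\xrightarrow{a\,\mid\,\id}1
\qquad\text{and}\qquad
1\xrightarrow{\id\,\mid\,\id}1\,,
\]
which puts~$0\w$ and~$1\w$ in the same component. This automaton is not
invertible, so the results of~\cite{GKP15} do not apply as stated, but a
similar growth occurs: each component is obtained by doubling the previous one.

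The outcome is the well-known linear shape of these orbits~\cite{BG00}, in
Gray code order. We need explicit coordinates, so we carry out the doubling.

\begin{definition}
Let~$\pi(\w)\in\{0,1\}$ be the parity of the number of zeros in~$\w$. The
\emph{rank} of the empty word is~$0$, and~$\rk(\xi\w)=2\rk(\w)+\pi(\xi\w)$
for~$\xi\in X$.
\end{definition}

\begin{lemma}\label{lem-line}
Let~$n\geq1$.
\begin{enumerate}
\item[(i)] The rank is a bijection~$X^n\to\{0,\dots,2^n-1\}$, and its binary digits
are affine functions over~$\Ftwo$ of the letters. The words~$1^n$ and~$1^{n-1}0$
have ranks~$0$ and~$2^n-1$.
\item[(ii)] The element~$a$ exchanges the words of ranks~$2\tau$ and~$2\tau+1$,
and~$a|_\w=\id$ for all~$\w\in X^n$.
\item[(iii)] Two distinct words are exchanged by an element of~$V$ if and only if
their ranks are~$2\tau+1$ and~$2\tau+2$ for some~$\tau$.
\item[(iv)] Each~$v\in V$ fixes~$1^n$ and~$1^{n-1}0$, with~$v|_{1^n}\in V$ and
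$v|_{1^{n-1}0}\in\{\id,a\}$. Its sections at all other words of~$X^n$ are trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
The words~$0\w$ and~$1\w$ have ranks~$2\rk(\w)$ and~$2\rk(\w)+1$ in some order, and
the digits of the rank are the values of~$\pi$ on the suffixes. This gives~(i)
and~(ii). Assertion~(iv) is read off the table.

We prove~(iii) by induction, the case~$n=1$ being empty. The sections at~$0$ of the
elements of~$V$ are~$\id$ and~$a$, and their sections at~$1$ range over~$V$. So the
pairs exchanged at level~$n+1$ are of two kinds. Those of the first kind are
obtained by prefixing~$0$ to a pair exchanged by~$a$; this turns the
ranks~$2\tau,2\tau+1$ into~$4\tau+1,4\tau+2$. Those of the second kind are obtained
by prefixing~$1$ to a pair exchanged by an element of~$V$; this turns the
ranks~$2\tau+1,2\tau+2$ into~$4\tau+3,4\tau+4$.
\qed\end{proof}

The component is thus a line with~$2^{n-1}$ edges labeled by~$a$, and non-trivial
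sections occur only at its two ends. We shall attach one step of a computation to
each of these edges.

%-----------------------------------------------------------------------
\section{The Gate Group}\label{sec-gates}

Fix an integer~$B\geq9$. A binary word~$\y=y_1y_2\cdots$ is divided into
\emph{blocks} of length~$B$, the last one being possibly incomplete. The
\emph{address} of a position~$i\in\Z$ is the element of~$\{1,\dots,B\}$ congruent
to~$i$ modulo~$B$. By convention, $y_i=0$ for~$i\leq0$.

\begin{definition}
Let~$\alpha$ be an address and let~$\Delta\subseteq\{1,\dots,B-1\}$ have at most two
elements. The \emph{gate}~$(\alpha,\Delta)$ is the transformation of~$X^*$ which
performs
\[y_i\ \leftarrow\ y_i+\prod_{\delta\in\Delta}y_{i-\delta}
\]
at every position~$i$ of address~$\alpha$. The \emph{gate group}~$\TB$ is the group
generated by the gates.
\end{definition}

There are at most~$B^3$ gates. Each is an involution, since it does not read the
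address it modifies. The gate~$(\alpha,\emptyset)$ flips the bits of
address~$\alpha$. The elements of~$\TB$ preserve prefixes, so they are determined
by their action on words made of complete blocks. We identify them with their
restrictions to such words.

\begin{proposition}\label{prop-shift}
If~$|\Sigma|\geq3$, then~$\TB$ embeds in~$\Aut(\Sigma^{-\N})$.
\end{proposition}

\begin{proof}
Assume that~$\Sigma$ contains~$0$, $1$, and~$\#$. Consider first the sequences with
finitely many~$\#$. Call \emph{chain} a maximal factor which is a non-empty prefix
of a word of~$(\#X^B)^*$. The union of two overlapping factors of this kind is again
of this kind, so distinct chains are disjoint. Changing bits does not alter the
chains. Let an element of~$\TB$ act on the word formed by the bits of each chain,
and fix all other letters. This defines a faithful action.

For a gate, the new letter at a position depends only on the old one and on the
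$2B+2$ preceding letters. Indeed, these tell whether the position holds a bit of a
chain, what its address is, and whether the chain contains a previous block. Each
gate thus extends to a map on~$\Sigma^{-\N}$ given by a local rule. The relations
between gates persist, because the sequences with finitely many~$\#$ are dense.
\qed\end{proof}

Gates have a short range, but their products can fetch distant bits.

\begin{lemma}\label{lem-fetch}
Let~$\alpha$ be an address and let~$\delta\geq1$ not be a multiple of~$B$. The
transformation~$R(\alpha,\delta)$, which performs~$y_i\leftarrow y_i+y_{i-\delta}$
at each position of address~$\alpha$, is a product of at most~$\delta^4$ gates.
\end{lemma}

\begin{proof}
For~$\delta<B$ it is a gate. Otherwise, choose~$\delta_1$ within distance~$1$
of~$\lfloor\delta/2\rfloor$ so that neither~$\delta_1$ nor~$\delta_2=\delta-\delta_1$
is a multiple of~$B$. Both are at most~$2\delta/3$. Put~$P=R(\alpha,\delta_1)$ and
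$Q=R(\alpha-\delta_1,\delta_2)$, addresses being taken modulo~$B$. The addresses
$\alpha$, $\alpha-\delta_1$, and~$\alpha-\delta$ are distinct, whence
$R(\alpha,\delta)=QPQP$. By induction, this requires at
most~$4(2\delta/3)^4<\delta^4$ gates.
\qed\end{proof}

From now on, $p$ is a sufficiently large integer, and
\[
n=2p+3,\qquad B=(2n+5)(n+1).
\]
In particular~$B<2^n$. The~$2n+5$ addresses divisible by~$n+1$ are called
\emph{main}. The~$n$ addresses which precede each of them serve as workspace. We
assume nothing about the values stored there.

\begin{definition}
Let~$z$ be a main address and let~$i$ stand for a position of address~$z$. A
\emph{form at}~$z$ is an affine function of those bits~$y_{i-\delta}$,
with~$1\leq\delta\leq2B^2$, whose address is main and different from~$z$. A
\emph{term at}~$z$ is a product of at most~$8nB$ forms at~$z$. For a sum~$P$ of
terms at~$z$, we denote by~$\add zP$ the transformation which adds~$P$ to the bit of
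address~$z$ in every block.
\end{definition}

\begin{proposition}\label{prop-compile}
There is an absolute constant~$C$ with the following property.
Let~$\lambda_1,\dots,\lambda_q$ be forms at~$z$, with~$1\leq q\leq8nB$. There is a
list of at most~$n^C$ gates, each with a color in~$\{0,\dots,q\}$, such that for
all~$\eta_1,\dots,\eta_q\in\Ftwo$ the transformation
\[
\add{z}{(\lambda_1+\eta_1)\cdots(\lambda_q+\eta_q)}
\]
is obtained by going through the list and applying the gates of color~$0$ and the
gates whose color~$\ell\geq1$ satisfies~$\eta_\ell=1$.

In particular, if~$P$ is a sum of~$m$ terms at~$z$, then~$\add zP$ is a product of at
most~$mn^C$ gates.
\end{proposition}

\begin{proof}
Put~$S=(2B^2)^5+2$. We show by induction on~$D$ that, for~$0\leq\theta\leq n-2D$,
the product of any non-empty family of at most~$2^D$ factors~$\lambda_\ell+\eta_\ell$
can be added at address~$z-\theta$ by a colored list of at most~$8^DS$ gates.

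Consider a single factor. Its offsets~$\delta$ are multiples of~$n+1$, so the bits
it reads precede the target, and their addresses differ from~$z-\theta$. We add them
one at a time by Lemma~\ref{lem-fetch}, and add the constant of~$\lambda_\ell$ by a
flip if needed. All these gates get color~$0$. One more flip, of color~$\ell$,
adds~$\eta_\ell$.

Split a longer product as~$P_1P_2$, with at most~$2^{D-1}$ factors in each part.
Let~$o_1$ and~$o_2$ be the bits of addresses~$z-\theta-1$ and~$z-\theta-2$; no form
reads them. Let~$Q_1$ add~$P_1$ to~$o_1$ and let~$Q_2$ add~$P_2$ to~$o_2$. The
induction hypothesis applies to both. Let~$G$ be the gate which adds~$o_1o_2$ to the
target. The sequence
\[
G,\ Q_1,\ G,\ Q_2,\ G,\ Q_1,\ G,\ Q_2
\]
restores~$o_1$ and~$o_2$, and adds to the target
\[
o_1o_2+(o_1+P_1)o_2+(o_1+P_1)(o_2+P_2)+o_1(o_2+P_2)=P_1P_2\,.
\]
It has at most~$4\cdot8^{D-1}S+4\leq8^DS$ gates.

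Finally take~$\theta=0$ and~$D=\lceil\log_2(8nB)\rceil$. Then~$2D\leq n$ for
large~$n$, and~$8^DS$ is bounded by a polynomial in~$n$. The last assertion follows,
since a term at~$z$ does not read the address~$z$.
\qed\end{proof}

%-----------------------------------------------------------------------
\section{Self-Liftable Programs}\label{sec-lift}

We now let~$F$ act on words over the auxiliary alphabet
\[
A=\Ftwo^2\times\{0,\dots,2^n-1\}\times X^n\times\Ftwo\,.
\]
The four components of a letter~$(e,t,\w,x)$ are its \emph{sign}, its \emph{tag},
its \emph{control}, and its \emph{bit}. Binary words encode words over~$A$, and words
over~$A$ carry binary words. We describe these two directions in turn.

\medbreak
Name the main bits of a block, from left to right,
\[
e_1,\ e_2,\quad t_1,\dots,t_n,\quad w_1,\dots,w_n,\quad u,\ u',\quad x\,.
\]
We use the same names for their addresses. Leaving out~$u$ and~$u'$, and reading the
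tag in binary, each block spells a letter of~$A$. A length-preserving
permutation~$\Psi$ of~$A^*$ therefore induces a permutation~$\widehat\Psi$
of~$(X^B)^*$, which fixes~$u$, $u'$, and the workspace. The
map~$\Psi\mapsto\widehat\Psi$ is an injective homomorphism.

\begin{definition}
A \emph{run} of a word over~$A$ is a maximal non-empty factor whose letters have the
same control and whose tags form a prefix of~$1,2,\dots,B,1,2,\dots,B,\dots$ Its
\emph{content} is the binary word formed by the bits of its letters.
\end{definition}

Distinct runs are disjoint, and some letters may belong to no run. Within a run, the
tag of a letter is the address of its bit in the content.

\medbreak
For a tag~$t$, define a homomorphism~$\chi_t\colon F\to\Ftwo$ as follows. It
is~$\varepsilon_1$, $\varepsilon_2$, or~$\varepsilon_3$ when~$t$ is the address
of~$w_1$, $e_1$, or~$e_2$ respectively, and it is zero otherwise. The formula
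\begin{equation}\label{eq-letter}
g\cdot(e,t,\w,x)=\bigl(e+\varepsilon(g),\ t,\ g(\w),\ x+\chi_t(g|_\w)\bigr)
\end{equation}
defines an action of~$F$ on~$A$ in which~$K$ acts trivially. We write~$\bar g$ for
the letter-by-letter action of~$g$ on~$A^*$. It preserves the positions of the runs,
since it fixes the tags and applies the same permutation to all controls.

The map~$\bar a$ merely flips the first letter of each control. The action of~$V$
becomes just as simple after a change of coordinates. For~$e\in\Ftwo^2$,
let~$v_e\in V$ satisfy~$\varepsilon(v_e)=e$. Let~$\Theta$ act letter by letter
on~$A^*$ through
\[
\Theta(e,t,\w,x)=\bigl(e,\ t,\ v_e(\w),\ x+\chi_t(v_e|_\w)\bigr).
\]

\begin{lemma}\label{lem-theta}
The map~$\Theta$ is an involution. For~$v\in V$, the map~$\Theta\bar v\Theta$
adds~$\varepsilon(v)$ to each sign and changes nothing else.
Moreover~$\widehat\Theta$ is a product of~$O(n^{C+1})$ gates.
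\end{lemma}

\begin{proof}
Formula~\eqref{eq-letter} induces an action on the triples~$(t,\w,x)$, and~$\Theta$
applies~$v_e$ to this triple. The first two assertions follow from~$v_e^2=\id$
and~$v_{e+\varepsilon(v)}\,v\,v_e=\id$.

To compute~$\widehat\Theta$, first add~$\chi_t(v_e|_\w)$ to~$x$. By
Lemma~\ref{lem-line}(iv), this function is non-zero for at most~$24$ values
of~$(e,t,\w)$, so it is a sum of at most~$24$ terms. Then, for~$\ell=n,n-1,\dots,2$,
add~$\varepsilon_1(v_e|_{w_1\cdots w_{\ell-1}})$ to~$w_\ell$. This function vanishes
unless~$w_1\cdots w_{\ell-1}=1^{\ell-2}0$, so it is a sum of at most four terms.
Proposition~\ref{prop-compile} applies at each step.
\qed\end{proof}

We come to the central notion. Let~$N$ be the least power of~$2$ with~$N\geq B^3$.
Fix a list~$G_0,\dots,G_{N-1}$ of gates in which every gate appears.
Put~$T=2^{n-1}$, and~$\tau(\w)=\lfloor\rk(\w)/2\rfloor$ for~$\w\in X^n$.

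\begin{definition}
A \emph{program} is a function~$s\colon\{0,\dots,T-1\}\to\Ftwo$. Its \emph{step at
time}~$\tau$ is
\[
\gamma_\tau=(G_{\tau\bmod N})^{s(\tau)}.
\]
Let~$\Phi_s$ be the involution of~$A^*$ which applies~$\gamma_{\tau(\w)}$ to the
content of each run whose control~$\w$ has odd rank, and changes nothing else. The
program is \emph{self-liftable} if
\begin{equation}\label{eq-fix}
\gamma_{T-1}\cdots\gamma_1\gamma_0=\widehat\Phi_s\,\widehat\Theta\,.
\end{equation}
\end{definition}

Since~$F$ is a free product, every program~$s$ defines an action~$\rho$ of~$F$
on~$A^*$ by
\[
\rho(a)=\Phi_s\,\bar a\,\Phi_s
\qquad\text{and}\qquad
\rho(v)=\bar v\quad\text{for }v\in V.
\]
We write~$\widehat\rho(g)$ for~$\widehat{\rho(g)}$. The map~$\rho(g)$ preserves the
positions of the runs, and it differs from~$\bar g$ only on their contents.

Consider a run with control~$\w$. The map~$\rho(a)$ applies~$\gamma_{\tau(\w)}$ to
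its content, because exactly one of~$\w$ and~$a(\w)$ has odd rank. The map~$\rho(v)$
flips the bits of each address~$t$ such that~$\chi_t(v|_\w)=1$. Hence,
for every~$g\in F$, the content is transformed by an element~$\Gamma(g,\w)$ of~$\TB$
which depends only on~$g$ and~$\w$, and
\[
\Gamma(gg',\w)=\Gamma(g,g'(\w))\,\Gamma(g',\w).
\]
The next statement justifies our terminology. Up to a change of coordinates,
$g$~acts inside a run as its section acts on the encoded word.

\begin{proposition}\label{prop-lift}
Let~$s$ be self-liftable. There are elements~$\Psi_\w\in\TB$, for~$\w\in X^n$, such
that all~$g\in F$ and~$\w\in X^n$ satisfy
\begin{equation}\label{eq-lift}
\Gamma(g,\w)=\Psi_{g(\w)}\;\widehat\rho(g|_\w)\;\Psi_\w^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Put~$\Psi_\w=\gamma_{j-1}\cdots\gamma_0\,\widehat\Theta$,
where~$j=\lceil\rk(\w)/2\rceil$. By Lemma~\ref{lem-line}(i) and~\eqref{eq-fix}, the
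values at the two ends of the line are
\[
\Psi_{1^n}=\widehat\Theta
\qquad\text{and}\qquad
\Psi_{1^{n-1}0}=\widehat\Phi_s\,.
\]
Both sides of~\eqref{eq-lift} obey the same rule for products, so it suffices to
check the generators.

For~$g=a$, the section is trivial and
$\Psi_{a(\w)}\Psi_\w^{-1}=\gamma_{\tau(\w)}$, as required.

Let~$g=v\in V$ and put~$v'=v|_\w$. If~$\w$ is not an end of the line, then~$v'=\id$,
and~$\Psi_{v(\w)}=\Psi_\w$ by Lemma~\ref{lem-line}(iii). Both sides are then trivial.

If~$\w=1^n$, then~$v'\in V$, and~$\Gamma(v,\w)$ adds~$\varepsilon(v')$
to~$(e_1,e_2)$ in each block. By Lemma~\ref{lem-theta}, this
is~$\widehat\Theta\,\widehat\rho(v')\,\widehat\Theta$.

If~$\w=1^{n-1}0$, then either~$v'=\id$ and both sides are trivial, or~$v'=a$. In the
latter case~$\Gamma(v,\w)$ flips~$w_1$ in each block. This is the transformation
induced by~$\bar a=\Phi_s\,\rho(a)\,\Phi_s$.
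\qed\end{proof}

\begin{proposition}\label{prop-embed}
If there is a self-liftable program, then~$\Gr$ embeds in~$\TB$.
\end{proposition}

\begin{proof}
Let~$s$ be such a program. We first show that~$\rho(g)$ is trivial for~$g\in K$, by
induction on~$|g|$. Let~$g\neq\id$ and~$\w\in X^n$. We have~$g(\w)=\w$,
and~$\rho(g|_\w)$ is trivial by Lemma~\ref{lem-contract} and the induction
hypothesis. By~\eqref{eq-lift}, $\Gamma(g,\w)$ is the identity of~$\TB$. It thus
fixes all contents, including those whose last block is incomplete. As~$\bar g$ is
trivial too, so is~$\rho(g)$.

Conversely, suppose that~$\rho(g)$ is trivial. Then~$g$ fixes every
control~$\w\in X^n$. Every non-empty binary word is the content of some run with
control~$\w$, so~$\Gamma(g,\w)$ is trivial. By~\eqref{eq-lift}, $\rho(g|_\w)$ is
trivial. Repeating the argument with the sections, we find that~$g$ fixes all words
whose length is a multiple of~$n$. Hence~$g\in K$.

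The kernel of~$\widehat\rho$ is therefore~$K$. It remains to locate its image. We
have~$\widehat\Theta\in\TB$ by Lemma~\ref{lem-theta}, and then~$\widehat\Phi_s\in\TB$
by~\eqref{eq-fix}. Finally, $\widehat\rho(a)$ is the conjugate of a flip
by~$\widehat\Phi_s$, and each~$\widehat\rho(v)$ is the conjugate of a product of
flips by~$\widehat\Theta$.
\qed\end{proof}

%-----------------------------------------------------------------------
\section{Main Result}\label{sec-main}

We still have to solve~\eqref{eq-fix}. The difficulty is that~$\Phi_s$ consults the
program~$s$, and listing all values of~$s$ would take more than~$T$ steps. We get
around this with a table~$r$ which the program uses in two ways: it executes~$r$ as
a list of instructions, and it scans~$r$ as data. Apart from the scans, the
computation is short and independent of~$r$, so it can be stored in~$r$.

\begin{proposition}\label{prop-exist}
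For every sufficiently large~$p$, there is a self-liftable program.
\end{proposition}

\begin{proof}
Since~$T=2^{2p+2}$, each time can be written uniquely as
\[
\tau=h\,2^{2p}+j\,2^p+k,\qquad 0\leq h<4,\quad 0\leq j,k<2^p.
\]
We call~$h$ the \emph{quarter} of~$\tau$. We denote the binary digits of~$j$
by~$j_1,\dots,j_p$, the most significant being~$j_p$. For large~$p$, the integer~$N$
divides~$2^{p-1}$, so~$\tau\equiv k\pmod N$. Any function of~$\tau$ is also viewed as
a function of a control, through~$\tau=\tau(\w)$. By Lemma~\ref{lem-line}(i), the
digits of~$h$, $j$, and~$k$ then become affine functions of~$w_1,\dots,w_n$.

\medbreak\noindent\emph{Step 1: scanning a table.}
A \emph{table} is a function~$r\colon\{0,\dots,2^p-1\}\to\Ftwo$. Let~$L_r$ be the
transformation which, in each block, adds~$r(j(\w))$ to~$u$, where~$\w$ is the control
spelled by the block. Let~$J_\ell$ be the form at~$u$ which gives the $\ell$-th digit
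of~$j(\w)$. Then
\begin{equation}\label{eq-scan}
L_r=\prod_{j=0}^{2^p-1}\add{u}{(J_1+1+j_1)\cdots(J_p+1+j_p)\,r(j)}\,,
\end{equation}
and the factors commute.

Apply Proposition~\ref{prop-compile} to the~$p+1$ forms~$J_1+1,\dots,J_p+1,0$. It
provides a single colored list of~$M\leq n^C$ gates, independent of~$j$ and~$r$. This
list yields the $j$-th factor of~\eqref{eq-scan} when
\[
(\eta_1,\dots,\eta_{p+1})=(j_1,\dots,j_p,r(j)).
\]
Choose~$0\leq k_1<\dots<k_M<MN$ such that~$G_{k_i\bmod N}$ is the $i$-th gate of the
list. For large~$p$ we have~$MN\leq2^p$. Let~$I_\ell$ be the set of those~$k_i$ whose
gate has color~$\ell$.

\medbreak\noindent\emph{Step 2: the program attached to a table.}
Define
\begin{align*}
\sigma(\tau)&=[h\text{ odd}]\,\Bigl([k\in I_0]+\sum_{\ell=1}^p[k\in I_\ell]\,j_\ell\Bigr),\\
\kappa(\tau)&=[h\text{ odd}]\,[k\in I_{p+1}]\ +\ [h=2j_p]\,[k=(j\bmod N)],\\
s_r(\tau)&=\sigma(\tau)+\kappa(\tau)\,r(j).
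\end{align*}
The functions~$\sigma$ and~$\kappa$ do not depend on~$r$. Each is a sum of at
most~$M+1$ products of at most~$n$ affine functions of the digits of~$\tau$.

By Step~1, the steps of~$s_r$ in quarter~$1$ have product~$L_r$, and so do those in
quarter~$3$. In quarter~$0$, the program goes through the integers~$j<2^{p-1}$ in
increasing order and applies~$G_{j\bmod N}$ whenever~$r(j)=1$. In quarter~$2$ it does
the same for the integers~$j\geq2^{p-1}$. Denoting the products over these two
quarters by~$H_0(r)$ and~$H_2(r)$, we get
\begin{equation}\label{eq-steps}
\gamma_{T-1}\cdots\gamma_0=L_r\,H_2(r)\,L_r\,H_0(r).
\end{equation}
A table can select any one gate in each interval of~$N$ consecutive values of~$j$.
Hence~$H_0(r)$ and~$H_2(r)$ can be made equal to any two prescribed products of at
most~$2^{p-1}/N$ gates.

\medbreak\noindent\emph{Step 3: the local rule of~$\Phi_s$.}
Consider the $i$-th letter of a word over~$A$. Let~$\w$ be its control, let~$x_i$ be
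its bit, and write~$G_{\tau(\w)\bmod N}=(\alpha,\Delta)$. Put~$m_i=1$ if~$\w$ has odd
rank, the letter lies in a run, and its tag is~$\alpha$. Put~$m_i=0$ otherwise. Let
\[
f_i=m_i\prod_{\delta\in\Delta}x_{i-\delta}\,,
\]
where a bit outside the run of the $i$-th letter counts as~$0$. The functions~$m$
and~$f$ do not depend on any program, and~$\Phi_s$ adds~$s(\tau(\w))f_i$ to~$x_i$.

Within a run, all letters with~$m=1$ have the same tag, and~$f$ only reads bits of
that run which have other tags. Since~$m$ reads no bit~$x$ at all, we obtain:
\begin{equation}\label{eq-stable}
\text{changing bits~$x_i$ at positions where~$m_i=1$ alters neither~$m$ nor~$f$.}
\end{equation}

Next we express~$m$ and~$f$ in terms of the encoding blocks. We split them according
to the~$N$ possible values of~$\tau(\w)\bmod N$, each of which
fixes~$(\alpha,\Delta)$. Prescribing this value and the parity of the rank takes at
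most~$n$ affine conditions. The letter has tag~$\alpha$ and lies in a run if and only
if the~$\alpha$ letters ending at position~$i$ have control~$\w$ and
tags~$1,\dots,\alpha$. In that case, the positions~$i-\delta$ with~$\delta<\alpha$ lie
in the same run. Those with~$\alpha\leq\delta<B$ do so if and only if the~$B$ letters
before these have control~$\w$ and tags~$1,\dots,B$.

These requirements amount to at most~$4nB$ affine conditions on the last~$2B$ blocks.
They fail, as they should, when they involve a block before the beginning of the word,
since such a block is read as having tag~$0$. Consequently~$m$ is a sum of~$N$ terms
at~$x$, and~$f$ is a sum of~$N$ terms at~$u'$. Each of these terms has at
most~$4nB+n+2$ factors.

\medbreak\noindent\emph{Step 4: computing~$\widehat\Phi_{s_r}$.}
Let~$\mu$ be one of the two functions~$\sigma$ and~$\kappa u$ of a block. Let~$E_\mu$
be the transformation which adds~$\mu f$ to~$x$ in each block. As~$f$ reads the
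address~$x$, we go through the auxiliary bit~$u'$ and put
\[
Z=\add{x}{\mu\,m\,u'}\,,\qquad Y=\add{u'}{f}\,.
\]
By~\eqref{eq-stable}, neither~$Z$ nor~$Y$ alters~$\mu$, $m$, or~$f$. So~$YZYZ$
restores~$u'$, and adds to~$x$ the value
\[
\mu mu'+\mu m(u'+f)=\mu mf=\mu f.
\]
Thus~$E_\mu=YZYZ$. The function~$\mu mu'$ is a sum of at most~$(M+1)N$ terms at~$x$.
By Proposition~\ref{prop-compile}, $E_\mu$ is a product of at most~$2(M+2)Nn^C$ gates.

Using~\eqref{eq-stable} again, the product~$L_rE_{\kappa u}L_rE_{\kappa u}E_\sigma$
restores~$u$, and adds to~$x$ the value
\[
\sigma f+\kappa uf+\kappa\bigl(u+r(j(\w))\bigr)f=s_r(\tau(\w))\,f.
\]
It therefore equals~$\widehat\Phi_{s_r}$, and every table~$r$ satisfies
\begin{equation}\label{eq-target}
\widehat\Phi_{s_r}\,\widehat\Theta
=L_r\;E_{\kappa u}\;L_r\;\bigl(E_{\kappa u}E_\sigma\widehat\Theta\bigr).
\end{equation}

\medbreak\noindent\emph{Step 5: choosing the table.}
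The transformations~$E_{\kappa u}$ and~$E_{\kappa u}E_\sigma\widehat\Theta$ do not
depend on~$r$. By Step~4 and Lemma~\ref{lem-theta}, they are products of gates whose
number is bounded by a fixed polynomial in~$n$. We have~$n=2p+3$ and~$N<2B^3$, so this
number is at most~$2^{p-1}/N$ for large~$p$. By Step~2, some table~$r$ satisfies
\[
H_0(r)=E_{\kappa u}E_\sigma\widehat\Theta
\qquad\text{and}\qquad
H_2(r)=E_{\kappa u}\,.
\]
Comparing~\eqref{eq-steps} with~\eqref{eq-target} shows that~$s_r$ is self-liftable.
\qed\end{proof}

All the pieces are now in place.

\begin{theorem}\label{thm-main}
The first Grigorchuk group embeds in the automorphism group of the one-sided full shift
over~$\Sigma$ if and only if~$|\Sigma|\geq3$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop-exist} and~\ref{prop-embed}, the group~$\Gr$ embeds in~$\TB$
for some~$B$. Proposition~\ref{prop-shift} then gives the embedding
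for~$|\Sigma|\geq3$. For~$|\Sigma|\leq2$, the automorphism group has at most two
elements~\cite{Hed69}.
\qed\end{proof}

\begin{corollary}
The automorphism group of every infinite two-sided mixing shift of finite type, and in
particular~$\Aut(\Sigma^\Z)$ for~$|\Sigma|\geq2$, contains a finitely generated
infinite torsion group of intermediate growth.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm-main}, $\Gr$ embeds in the automorphism group of the two-sided full
shift on three letters. Kim and Roush~\cite{KR90} proved that the automorphism group of
any two-sided full shift embeds in that of any infinite mixing shift of finite type.
The stated properties of~$\Gr$ are those of~\cite{Gri80,Gri84}.
\qed\end{proof}

Note that the Mealy automaton of~$\Gr$ was not used as a black box. The construction
relies on its components being lines, along which the steps of a computation can be
laid out without any compatibility condition. It says nothing about self-similar groups
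whose orbits are higher-dimensional, such as the integer Heisenberg group, whose
embeddability was asked about in~\cite{KR90}. There, a self-liftable program would also
have to return the same result along different routes.

\end{document}
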